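# Lang's hyperbolicity conjecture for moduli spaces of K3 surfaces of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an orthogonal modular variety of given dimension and large discriminant, such as the moduli space of K3 surfaces of large degree, has a Baily–Borel compactification which is Kobayashi hyperbolic modulo the boundary and finitely many special subvarieties.

## 1 Introduction

The conjectures of Green–Griffiths and Lang (see [GG], [La]) predict that a projective variety of general type has a proper closed subvariety which contains all its entire curves, and modulo which it is Kobayashi hyperbolic. For arithmetic quotients, the basic result is due to Nadel [Na]:

**Theorem 1.** *Let $\Gamma$ be an arithmetic group acting on a bounded symmetric domain $D$. There is a subgroup $\Gamma'$ of finite index such that every nonconstant entire curve in the Baily–Borel compactification of $\Gamma'\backslash D$ lies in the boundary.*

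Our aim is to treat quotients of orthogonal type without passing to a subgroup. The main example is the moduli space $\mathcal F_{2d}$ of quasi-polarized K3 surfaces of degree $2d$. It is of general type for $d>61$ [GHS1], and its smooth projective models are simply connected [GHS2]. For every $d$ it contains a unirational divisor, formed by elliptic K3 surfaces, so the exceptional set must meet the interior.

Theorem 1 was strengthened by Rousseau [Ro] and Brunebarbe [Br], still for groups of sufficiently high level. Without level structure, Rousseau and Touzet [RT] proved the Green–Griffiths–Lang conjecture for Hilbert modular varieties up to finitely many exceptions, using their holomorphic foliations. Bakker and Tsimerman [BT] showed that algebraic curves of small gonality on modular diagonal quotient surfaces of large level are special. To my knowledge, the degeneracy of entire curves was not known for any compactified $\mathcal F_{2d}$ of general type.

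The proof rests on an inequality of Ahlfors type, bounding the area of a holomorphic disc by the length of its boundary. It takes from Saleur [Sa] the idea of using such an inequality, which is obtained there from parallel curves and length–area estimates. Saleur, like Duval [Du] and Liu–Yang–You [LYY], starts from a hyperbolic target. Here the inequality is proved first, and hyperbolicity follows from it.

Let $T$ be an even lattice of signature $(2,n)$, and let $D_T$ be one component of
$$\{[\omega]\in\mathbb P(T\otimes\mathbb C) : (\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.$$
Let $\Gamma_T$ be the group of isometries which preserve $D_T$ and act trivially on $T^\vee/T$. Put $X_T=\Gamma_T\backslash D_T$, and let $X_T^*$ be its Baily–Borel compactification. Discriminants are taken in absolute value.

For $\delta\ge1$, let $Z_T(\delta)\subset X_T$ be the image of the points of $D_T$ which lie in $\mathbb P(T'\otimes\mathbb C)$ for some primitive sublattice $T'\subset T$ of signature $(2,n')$ with $\operatorname{disc}T'\le\delta$. These sublattices form finitely many $\Gamma_T$-orbits. So when $\operatorname{disc}T>\delta$, the set $Z_T(\delta)$ is a finite union of proper special subvarieties.

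Our result is the following.

**Theorem 2.** *For every $n\ge3$ there is a constant $\delta$ such that, whenever $\operatorname{disc}T>\delta$, the variety $X_T^*$ is Kobayashi hyperbolic modulo $Z_T(\delta)\cup(X_T^*\setminus X_T)$. That is, two distinct points are at positive Kobayashi pseudodistance unless both belong to this set. In particular, this set contains every nonconstant entire curve.*

The space $\mathcal F_{2d}$ is $X_T$ for a lattice of signature $(2,19)$ and discriminant $2d$. Thus the conjectures of Green–Griffiths and Lang hold for its Baily–Borel compactification, and for every resolution of it, for all but finitely many $d$. An entire curve which meets $\mathcal F_{2d}$ parametrizes surfaces whose polarization lies in a primitive sublattice of the Picard lattice of discriminant at most $\delta$, a bound independent of $d$. The proof gives no numerical value for $\delta$.

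## 2 Proof of the theorem

We cut a disc along parallel curves into pieces of bounded diameter. Each piece either satisfies a linear isoperimetric inequality or lies near a special subvariety of small discriminant. The area near these subvarieties is controlled by plurisubharmonic functions on wide tubes, an idea of Hwang and To [HT] which is also used in [BT].

We begin by placing all the varieties $X_T$ over a single one. Fix an even unimodular lattice $\Lambda$ of signature $(2,m)$ with $m\ge 2n+2$. By [Ni, Theorem 1.12.4], $T$ embeds primitively in $\Lambda$. Its orthogonal complement $N$ is negative definite, with $\operatorname{disc}N=\operatorname{disc}T$, and $\Gamma_T$ extends by the identity on $N$. Let $D\supset D_T$ be the domain of $\Lambda$ and $O^+(\Lambda)$ the group of isometries preserving it. Let $G\subset O^+(\Lambda)$ be the congruence subgroup of level $3$, which is neat, and let $k_0$ be its index. Put $M=G\backslash D$.

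Let $\lambda$ be the line bundle with fibre $\mathbb C\omega$ at $[\omega]$. Choose modular forms $F_0,\dots,F_\nu$ of weight $w$ which embed the Baily–Borel compactification of $O^+(\Lambda)\backslash D$ in $\mathbb P^\nu$. They also define finite maps from $M^*$ and $X_T^*$ to $\mathbb P^\nu$. The metric $\|\omega\|^2=(\sum|F_j(\omega)|^2)^{-1/w}$ on $\lambda$ has curvature $\beta$, equal to $1/w$ times the pull-back of the Fubini–Study form.

Each $v\in\Lambda\otimes\mathbb R$ defines a section $\sigma_v=(\,\cdot\,,v)$ of $\lambda^{-1}$ over $D$, with norm $\|\sigma_v\|=|(\omega,v)|/\|\omega\|$. We write $\nabla$ for the Chern connection. For a negative definite sublattice $W$, put $\|\sigma_W\|^2=\sum\|\sigma_{w_i}\|^2$, where $(w_i)$ is an orthonormal basis of $W\otimes\mathbb R$ for $-(\,,)$. Away from the zeros,
$$dd^c\log\|\sigma_v\|^2=\beta,\qquad dd^c\log\|\sigma_W\|^2\ge\beta .$$

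We also need toroidal compactifications (see [AMRT]). A zero-dimensional cusp corresponds to a primitive isotropic vector $e$, and carries a fan in the closed positive cone of the Lorentzian lattice $\Lambda_e=e^\perp/\mathbb Ze$. For each $B\ge1$, fix a smooth projective toroidal compactification $M_B$ of $M$, with simple normal crossing boundary, such that:

> $(*)$ each cone lies on one side of every hyperplane $u^\perp$ with $u\in\Lambda_e$ and $-B\le(u,u)<0$.

Such subdivisions by arrangements are familiar from [Lo]. To see that they exist, suppose that $u^\perp$ separates two generators $\rho,\rho'$ of a cone. The projections of $u$ on the Lorentzian plane $\langle\rho,\rho'\rangle$ and on its orthogonal both have square in $[-B,0]$. This bounds the second projection and the positive integer $-(\rho,u)(\rho',u)$, so only finitely many $u$ cross a given cone. We may therefore cut any admissible fan by these hyperplanes, and then take a smooth projective refinement [Pi, Chapter 9].

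Let $A$ be an ample line bundle on $M_B$ with curvature $\alpha>0$. Let $s_i$ be sections defining the boundary components, with $|s_i|<1/3$. For small $\varepsilon$, the form
$$\kappa_B=\alpha-\varepsilon\sum dd^c\log(-\log|s_i|^2)$$
is a complete Kähler metric on $M$, of Poincaré type along the boundary. We write $\kappa=\kappa_1$.

Since $\lambda$ is ample on $M^*$ and $M_B\to M^*$ is an isomorphism over $M$, some bundle $\lambda^{c_B}\otimes A^{-1}$ has global sections $t_j$ with no common zero in $M$. The function $\Phi_B=\log\sum\|t_j\|^2-\varepsilon\sum\log(-\log|s_i|^2)$ is smooth on $M$, is bounded above, and satisfies
$$dd^c\Phi_B\ge\kappa_B-c_B\beta .\tag{1}$$

Finally, there are a neighbourhood $\mathcal O$ of the zero-dimensional cusps in $M^*$ and a bounded smooth function $\Theta$ on $M$ such that
$$dd^c\Theta\ge \mathbf 1_{\mathcal O}\,\beta-\tfrac14\beta .\tag{2}$$
Indeed, for a unit vector $c\in\mathbb C^{\nu+1}$, the function $\log(t^2+\|Z\wedge c\|^2/\|Z\|^2)$ on $\mathbb P^\nu$ has $dd^c$ at least $-1$ times the Fubini–Study form, and equal to $t^{-2}$ times that form at $[c]$. Take a small multiple of the sum of these functions over the images of the cusps, and then take $t$ small.

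The theorem follows from three properties, in which no constant depends on $T$.

1. *Let $U$ be a plane domain with a complete Riemannian metric, and let $R>0$. There is a locally finite Lipschitz partition of unity $(\xi_P)$ on $U$, with $\sum|d\xi_P|\le4/R$, whose supports have diameter at most $64R$.*

2. *Let $B\ge1$ and $v\in\Lambda\setminus\{0\}$. Derivatives are measured with $\kappa_B$.*
   - *(a) If $(v,v)\ge0$, then $\sigma_v$ has no zero and $\|\nabla\sigma_v\|\le C_B\|\sigma_v\|$.*
   - *(b) If $-B\le(v,v)<0$, then $\|\nabla\sigma_v\|\le C_B(1+\|\sigma_v\|)$.*
   - *(c) For each $K$ there is a finite subset of $\Lambda$ into which, for every $x\in D$, some element of $G$ sends all the $v$ with $-B\le(v,v)<0$ and $\|\sigma_v(x)\|\le K$.*

3. *For each $L$ there are $B_0,K_0\ge1$ with the following property. Let $x\in D$ have image outside $\mathcal O$. Let $H\subset G$ be generated by loops of $\kappa$-length at most $L$ based at this image. Then either $H$ fixes a nonzero $v\in\Lambda$ with $(v,v)\ge0$, or $W=\Lambda^H$ is negative definite, with $\operatorname{disc}W\le B_0$ and $\|\sigma_W(x)\|\le K_0$.*

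We first deduce Theorem 2, and then prove the properties.

**The choice of $\delta$.** Suppose that $(v,v)\ge0$, $v\neq0$, and that $\log\|\sigma_v\|^2$ is single-valued along a holomorphic curve in $M$. Integration by parts and Property 2(a) give a linear isoperimetric inequality on this curve:
$$\int\xi\,\beta\le C_0\int|d\xi|\,\kappa\tag{3}$$
for every compactly supported Lipschitz function $\xi\ge0$. The constant $C_0$ depends only on $\Lambda$. Fix $R$ with $4C_0c_1\sqrt{k_0}/R\le\frac14$, put $L=300k_0R$, and let $B_0,K_0$ be given by Property 3.

We now define numbers $K^{(j)}$ and $B_{j+1}$ for $j=0,\dots,m$. Suppose that $B_j$ is known. By Minkowski reduction there is $B'_j$ such that every negative definite $W\subset\Lambda$ with $\operatorname{disc}W\le B_j$ has a basis of vectors of square at least $-B_j'$. These bases have finitely many Gram matrices. Property 2(b) therefore gives a constant $A_j$ such that $\psi_W=\log\|\sigma_W\|^2$ satisfies
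$$d\psi_W\wedge d^c\psi_W\le A_j\,\kappa_{B'_j}\qquad\text{where }\|\sigma_W\|\ge1 .$$
Choose $K^{(j)}>K_0$ so large that
$$\varepsilon_j=\frac{A_j}{\log(K^{(j)}/K_0)}\quad\text{satisfies}\quad \varepsilon_j\,c_{B_j'}\le\frac1{4(m+1)} .$$

Suppose that two such lattices $W,W'$ both have $\|\sigma\|<2K^{(j)}$ at some point. By Property 2(c), applied to their reduced bases, the pair $(W,W')$ belongs to one of finitely many $G$-orbits. Hence there is $B_{j+1}\ge B_j$ such that $\operatorname{disc}(W\cap W')\le B_{j+1}$ for all such pairs.

Put $\delta=B_{m+1}$. From now on assume that $\operatorname{disc}N=\operatorname{disc}T>\delta$, and write $Z=Z_T(\delta)$.

**Potentials along the special subvarieties.** Let $\mathcal W_j$ be the set of primitive negative definite sublattices $W\supset N$ such that:

- $\operatorname{disc}W\le B_j$;
- no proper primitive sublattice of $W$ containing $N$ has discriminant at most $B_{j+1}$.

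This set is $\Gamma_T$-invariant. At each point of $D_T$, at most one $W\in\mathcal W_j$ has $\|\sigma_W\|<2K^{(j)}$, since otherwise $W\cap W'$ would contradict the second condition. Moreover $W^\perp\subset T$ is primitive of discriminant at most $\delta$, so the zeros of $\sigma_W$ lie over $Z$.

Let $\chi$ be a smooth concave function with $\chi(t)=t$ for $t\le2\log K_0$, constant for $t\ge2\log K^{(j)}$, and such that $\chi''\ge-1/\log(K^{(j)}/K_0)$. Define $\Psi_j=\chi(\psi_W)$ where some $W\in\mathcal W_j$ has $\|\sigma_W\|<2K^{(j)}$, and $\Psi_j=\max\chi$ elsewhere. Only finitely many $W$ occur near a given point. So $\Psi_j$ is $\Gamma_T$-invariant, bounded above, and smooth outside the preimage of $Z$. There it satisfies
$$dd^c\Psi_j\ge\mathbf 1_{E_j}\,\beta-\varepsilon_j\,\kappa_{B'_j},\tag{4}$$
where $E_j$ is the set on which $\|\sigma_W\|\le K_0$ for some $W\in\mathcal W_j$.

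The sets $E_j$ cover every point at which $\|\sigma_W\|\le K_0$ for some primitive negative definite $W\supset N$ with $\operatorname{disc}W\le B_0$. Indeed, put $W_0=W$. As long as $W_j\notin\mathcal W_j$, choose a primitive $W_{j+1}\subsetneq W_j$ containing $N$ with discriminant at most $B_{j+1}$. The rank decreases, so the process stops at some $j\le m$, and $\|\sigma_{W_j}\|\le\|\sigma_W\|$.

**An Ahlfors inequality.** Write $\mathbb D_r=\{|z|<r\}$. We use the mean value inequality for holomorphic curves [MS, Lemma 4.3.1]: there is $\varepsilon_0>0$ such that a holomorphic map $\mathbb D_r\to\mathbb P^\nu$ of area at most $\varepsilon_0$ has derivative at most $C/r$ on $\mathbb D_{r/2}$.

Fix a compact set $\mathcal K\subset X_T\setminus Z$. Let $f_0:\mathbb D_{r_*}\to X_T^*$ be holomorphic, with $r_*>1$ and $f_0(0)\in\mathcal K$. Assume that the induced map to $\mathbb P^\nu$ has area exactly $\varepsilon_0$ on $\mathbb D_1$. We shall bound $r_*$. Below, $O(1)$ denotes a quantity bounded in terms of $T$ and $\mathcal K$.

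Pull back the covering of $X_T^*$ defined by $G\cap\Gamma_T$, and normalize a component. This gives a connected branched covering $\varphi:\Sigma\to\mathbb D_{r_*}$ of degree $k\le k_0$. Outside a discrete set, $\Sigma$ maps to $(G\cap\Gamma_T)\backslash D_T$, hence to $M$, with monodromy fixing $N$. We omit pull-backs from the notation. For a nonnegative form $a$ on $\Sigma$, put
$$\langle a\rangle_r=\int_\Sigma\log^+\frac r{|\varphi|}\;a .$$
The mean value inequality gives $\langle\beta\rangle_1=O(1)$.

Let $u$ be one of the functions $\Phi_B,\Theta,\Psi_j$. It is bounded above, and it is $O(1)$ at the points over $0$. Outside a discrete subset of $\Sigma$ it satisfies $dd^cu\ge a-b$, with $a,b\ge0$ as in (1), (2) or (4). If $b$ has locally finite mass on $\Sigma$, then adding a local potential of $b$ to $u$ gives a subharmonic function, which extends across the discrete set. So $a$ has locally finite mass, and Jensen's formula gives $\langle a\rangle_r\le\langle b\rangle_r+O(1)$. Applying this to (1) first, and then to (2) and (4), we obtain
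$$\langle\kappa_B\rangle_r\le c_B\langle\beta\rangle_r+O(1),\tag{5}$$
$$\langle\mathbf 1_{\mathcal O}\beta\rangle_r+\sum_{j=0}^m\langle\mathbf 1_{E_j}\beta\rangle_r\le\tfrac12\langle\beta\rangle_r+O(1).\tag{6}$$

It remains to estimate the area of the set $E\subset\Sigma$ of points mapped neither to $\mathcal O$ nor to any $E_j$.

Remove from $\mathbb D_{r_*}$ the branch values of $\varphi$ and the points mapped to the boundary. Call the resulting domain $U$. Give it the complete metric $g=\varphi_*\kappa+\epsilon g_0$, where $g_0$ is its Poincaré metric and $\epsilon>0$. Let $(\xi_P)$ be given by Property 1. The support of each $\xi_P$ lies in an open ball of radius $65R$, and we call the components of the preimages of these balls *pieces*.

By lifting geodesics from the centre of the ball, we see that a piece is a connected union of at most $k$ open sets of radius at most $65R$. Its intrinsic diameter for $\varphi^*g$ is thus at most $130kR$. Since $\varphi^*g\ge\kappa$, its fundamental group at any base point is generated by loops of $\kappa$-length at most $L$.

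Consider a piece which meets $E$, and apply Property 3 to its monodromy group at a point of $E$. This group fixes $N$, so the second alternative would place the point in some $E_j$. The group therefore fixes a nonzero $v$ with $(v,v)\ge0$, and (3) holds on the piece.

Let $\eta\ge0$ be a compactly supported Lipschitz function on $U$. Apply (3) to $\eta\xi_P$ on each piece which meets $E$, and add the results:
$$\int_E\eta\,\beta\le C_0\int_\Sigma|d\eta|\,\kappa+\frac{4C_0}R\Big(\int_\Sigma\eta\,\varphi^*g\Big)^{1/2}\Big(\int_\Sigma\eta\,\kappa\Big)^{1/2}.$$
As $\epsilon\to0$, the integral of $\eta\,\varphi^*g$ tends to $k\int\eta\kappa$. Hence
$$\int_E\eta\,\beta\le C_0\int_\Sigma|d\eta|\,\kappa+\frac{4C_0\sqrt k}R\int_\Sigma\eta\,\kappa.\tag{7}$$
This remains true for $\eta$ compactly supported in $\mathbb D_{r_*}$. Indeed, the removed points can be cut off by functions of arbitrarily small Dirichlet energy, and $\kappa$ has locally finite mass.

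Let $a(t)$ be the $\kappa$-area of $\varphi^{-1}(\mathbb D_t)$ and $\ell(t)$ the $\kappa$-length of its boundary. For $1\le r<r_*$, take $\eta=\min(\log r,\log^+(r/|z|))$ in (7). By (5), the choice of $R$, and the bound $\langle\beta\rangle_1=O(1)$,
$$\langle\mathbf 1_E\beta\rangle_r\le C_0\int_1^r\ell(t)\frac{dt}t+\tfrac14\langle\beta\rangle_r+O(1).$$
Adding (6) and using (5) again, we reach the inequality announced in the introduction:
$$\tau(r):=\int_0^ra(t)\frac{dt}t=\langle\kappa\rangle_r\le4c_1C_0\int_1^r\ell(t)\frac{dt}t+O(1).\tag{8}$$

**The length–area argument.** The Cauchy–Schwarz inequality gives $\ell(t)^2\le2\pi k\,t\,a'(t)$ for almost every $t$. A second application gives
$$\Big(\int_1^r\ell(t)\frac{dt}t\Big)^2\le2\pi k\;\tau(r)\log\frac{a(r)}{a(1)} .$$
With (8), this yields $\tau(r)\le C\big(1+\log(a(r)/a(1))\big)$, where $C$ depends only on $T$ and $\mathcal K$. Since $\kappa$ dominates a multiple of $\beta$, we have $a(1)\ge c>0$, with $c$ depending only on $\Lambda$. Therefore
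$$\frac{d\tau}{d\log r}=a(r)\ge c\,\exp(\tau/C-1).$$
Integrating gives $\log r_*\le 3C/c$.

By rescaling, there is thus $r_0>0$ such that every holomorphic map $\mathbb D_1\to X_T^*$ sending $0$ into $\mathcal K$ has area at most $\varepsilon_0$ on $\mathbb D_{r_0}$, measured in $\mathbb P^\nu$. Its derivative in $\mathbb P^\nu$ is then uniformly bounded on $\mathbb D_{r_0/2}$.

The map $X_T^*\to\mathbb P^\nu$ is finite. So for each $p\in X_T\setminus Z$ and each neighbourhood $\mathcal U$ of $p$, there is $r>0$ such that every holomorphic map $\mathbb D_1\to X_T^*$ sending $0$ close enough to $p$ sends $\mathbb D_r$ into $\mathcal U$. Taking $\mathcal U$ hyperbolic, the usual chain argument [Ko, Chapter 3] shows that $p$ is at positive pseudodistance from every other point. This proves Theorem 2. ∎

**Proof of Property 1.** We cut twice along parallel curves. Decompositions of this kind are due to Klein, Plotkin and Rao [KPR] for graphs, and to Fujiwara and Papasoglu [FP] for planar metrics (see also [JL]). We give the argument in the form needed here.

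Rescale so that $R=1$, and put $\theta_j(t)=\max(0,1-|t-j|)$ for $j\in\mathbb Z$. Let $f$ be the distance to a point $o$. For each component $S$ of a band $\{|f-j|<2\}$, let $f_S$ be the distance to a point $o_S\in S$ in the path metric of $S$. For each $i\in\mathbb Z$ and each component $P$ of $\{x\in S:|f_S-i|<2\}$, put
$$\xi_P=\theta_j(f)\,\theta_i(f_S)\ \text{ on }P,\qquad \xi_P=0\ \text{ elsewhere}.$$
These functions form a locally finite Lipschitz partition of unity, with $\operatorname{supp}\xi_P\subset P$ and $\sum|d\xi_P|\le4$. It remains to show that $\operatorname{diam}P\le64$.

This is clear if $j\le1$ or $i\le12$. Otherwise the sets
$$Q_1=\{f\le j-2\},\qquad Q_2=\{x\in S:f_S<i-12\},\qquad Q_3=P$$
are nonempty, disjoint and path connected. Given $x\in P$, choose a path in $S$ from $x$ to $o_S$ of length less than $f_S(x)+1$. Let $x'$ be its first point with $f_S=i-7$. There are three paths issuing from $x'$.

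- The initial part of the chosen path joins $x'$ to $Q_3$, and $f_S\ge i-7$ on it.
- Its continuation, up to the first point with $f_S=i-13$, joins $x'$ to $Q_2$, and $f_S\le i-6$ on it.
- A minimizing geodesic from $x'$ towards $o$ reaches $Q_1$ after a length less than $4$. Until then it stays in $S$, with $i-11<f_S<i-3$.

Each path reaches one of the sets $Q_a$ and avoids the other two. All three stay at distance less than $16$ from $x$.

If $\operatorname{diam}P>64$, the connected set $P$ contains three points at mutual distances at least $32$. Their three tripods are disjoint. Extend each leg inside the corresponding $Q_a$ to a fixed point of $Q_a$. This gives a continuous map from the graph $K_{3,3}$ to the plane in which edges with no common vertex have disjoint images. No such map exists, by the Hanani–Tutte theorem [Tu]. ∎

**Proof of Property 2.** We compare $\|\sigma_v\|$ with the Hodge norms at $[\omega]$, defined by
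$$|\sigma_v|^2=\frac{|(\omega,v)|^2}{(\omega,\bar\omega)},\qquad |v|^2=4|\sigma_v|^2-(v,v).$$
The second is a Euclidean norm on $\Lambda\otimes\mathbb R$, and $|(v,v')|\le|v||v'|$. We have $\|\sigma_v\|^2=h\,|\sigma_v|^2$, where $h=(\omega,\bar\omega)/\|\omega\|^2$.

We recall the boundary charts of $M_B$ [AMRT]. At a cusp $e$, write $\Lambda=\langle e,e'\rangle\oplus\Lambda_e$, with $e'$ isotropic and $(e,e')=1$. The points of $D$ are
$$\omega=e'+z-\tfrac12(z,z)e,$$
where $z\in\Lambda_e\otimes\mathbb C$ and $y=\operatorname{Im}z$ lies in the positive cone. Then $(\omega,\bar\omega)=2(y,y)$.

Every boundary point has, for some $e$, a chart with coordinates $q_1,\dots,q_l,z'$, where
$$z=\sum_{i\le l}z_i\rho_i+z',\qquad q_i=\exp(2\pi\sqrt{-1}\,z_i).$$
Here the $\rho_i\in\Lambda_e$ generate a cone of the fan, and $z'$ ranges over a bounded subset of a complementary subspace. Write $y_i=\operatorname{Im}z_i$ and $y'=\operatorname{Im}z'$. There are two cases.

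- **(I)** The vector $\sum\rho_i$ has positive square, and the point lies over the cusp $e$.
- **(II)** We have $l=1$, the vector $\rho_1$ is isotropic, and $(y',\rho_1)$ is bounded below by a positive constant. The point lies over the boundary curve attached to the isotropic plane $\langle e,\rho_1\rangle$.

In such a chart $\|\omega\|$ is smooth and positive up to the boundary, and $\kappa_B$ is comparable to $\sum|dz_i|^2/y_i^2+|dz'|^2$. In both cases $(y,y)\to\infty$ when all the $y_i$ tend to infinity. Hence $h$ is bounded below on $M$, and $|e|=2|\sigma_e|\to0$. In case (II), $|\rho_1|=2|(z',\rho_1)||\sigma_e|\to0$ as well.

By homogeneity of $D$, the derivative of $\sigma_v$ for the Hodge connection has Hodge norm at most $C|v|$ with respect to the Bergman metric. By the Schwarz lemma in the charts, the Bergman metric is at most a multiple of $\kappa_B$. The two connections differ by $\pm\partial\log h$. This form is bounded, because in a chart $h=\|\sigma_e\|^2/|\sigma_e|^2$, where $\|\sigma_e\|$ is smooth and positive and $|e|=2|\sigma_e|$. Thus
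$$\|\nabla\sigma_v\|\le C\,h^{1/2}|v|.\tag{9}$$

If $(v,v)\ge0$, then $|v|\le2|\sigma_v|$, and (a) follows. If $(v,v)\ge-B$ and $|\sigma_v|\ge1$, then $|v|^2\le(4+B)|\sigma_v|^2$, and (b) follows. Since $h$ is bounded below, what remains of (b) and (c) concerns vectors with
$$-B\le(v,v)<0,\qquad|\sigma_v|\le A',$$
for a fixed constant $A'$. These vectors have bounded Hodge norm. Over a compact subset of $M$, both assertions then follow from (9) and the discreteness of $\Lambda$. So it is enough to work in an arbitrarily small chart around each boundary point.

In a small enough chart, the integer $(v,e)$ has absolute value less than $1$, so it vanishes. In case (II), $(v,\rho_1)$ vanishes for the same reason. Write $v=u+ce$ with $u\in\Lambda_e$, and put
$$\zeta=(\omega,v)=(z,u)+c,\qquad a_i=(\rho_i,u).$$
Then $\|\sigma_v\|$ is comparable to $|\zeta|$. For a fixed Euclidean norm $|\cdot|_0$ on $\Lambda_e\otimes\mathbb R$, we claim that
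$$|u|_0+\sum y_i|a_i|\le C(1+|\zeta|).\tag{10}$$

In case (I), the orthogonal of $\sum\rho_i$ is negative definite and $(u,u)\ge-B$. Hence $|u|_0\le C(1+\sum|a_i|)$. By $(*)$, the $a_i$ all have the same sign. So
$$|\operatorname{Im}\zeta|\ge\sum y_i|a_i|-C\Big(1+\sum|a_i|\Big),$$
which gives (10) when the $y_i$ are large.

In case (II), we have $a_1=0$. Thus $u=u_0+t\rho_1$, where $u_0$ is a bounded vector in a fixed complement of $\rho_1$ in $\rho_1^\perp$. Then $\operatorname{Im}\zeta=t(y',\rho_1)+O(1)$, which again gives (10).

Now $d\zeta=\sum a_i\,dz_i+(dz',u)$, so (10) gives $|d\zeta|\le C(1+|\zeta|)$. This proves (b).

For (c), translate by an element of $G$ so that $0\le\operatorname{Re}z_i\le1$. If $\|\sigma_v\|\le K$, then (10) bounds $u$ and $(z,u)$, hence also $c=\zeta-(z,u)$. This leaves finitely many vectors $v$. ∎

**Proof of Property 3.** Suppose that the property fails for a sequence $(x_i,H_i)$ with $B_0=K_0=i$. We may assume that the images of the $x_i$ converge to a point $p$ of $M_1$. This point does not lie over a zero-dimensional cusp.

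If $p\in M$, translate the $x_i$ so that they converge in $D$. By proper discontinuity, the generators of the $H_i$ lie in a finite set. Along a subsequence, $W=\Lambda^{H_i}$ is therefore constant. Either $W$ contains a nonzero vector of nonnegative square, or it is negative definite and $\|\sigma_W(x_i)\|$ is bounded. Both alternatives contradict the choice of the sequence.

Otherwise $p$ is a point of type (II), attached to an isotropic plane $I=\langle e,\rho_1\rangle$. It lies on the divisor $\Delta\subset M_1$ above an open boundary curve of $M^*$. Let $G_I$ be the stabilizer of $I$ in $G$. Since $G$ is neat, $G_I$ acts on $I$ with determinant $1$. Let $G_I^0$ be the group of translations $z\mapsto z+j\rho_1$. It is normal in $G_I$ and acts trivially on $I^\perp$.

A neighbourhood $\mathcal V$ of $\Delta$ is the quotient, by a free and proper action of $G_I/G_I^0$, of a neighbourhood of $\{q_1=0\}$ in the partial compactification of $G_I^0\backslash D$ [AMRT]. Translate the $x_i$ so that they converge in this partial compactification.

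The functions $\log(-\log|s_j|^2)$ are Lipschitz for $\kappa$. Hence the loops of length at most $L$ based at the image of $x_i$ approach $\Delta$ uniformly and stay away from the other boundary components. For large $i$, they lie in a fixed compact subset of $\mathcal V$, and they have bounded length for a smooth metric on $M_1$. It follows that $H_i\subset G_I$, and that the generators of $H_i$ lie in a fixed finite set modulo $G_I^0$. Along a subsequence, the image $\bar H$ of $H_i$ in $G_I/G_I^0$ is constant.

If $\bar H$ fixes a nonzero vector of $I$, then $H_i$ fixes an isotropic vector, which is a contradiction.

If it does not, then it fixes no nonzero vector of $\Lambda/I^\perp\cong I^\vee$ either, because the determinant identifies $I^\vee$ with $I$. Hence $W=\Lambda^{H_i}=(I^\perp)^{\bar H}$ is independent of $i$, and $W\cap I=0$. The form on $I^\perp$ is negative semidefinite with radical $I$, so $W$ is negative definite. For $v=u+ce\in I^\perp$, the function $(\omega,v)=(z',u)+c$ is bounded near the limit of the $x_i$. Thus $\|\sigma_W(x_i)\|$ is bounded, which is again a contradiction. ∎

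## References

[AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth compactifications of locally symmetric varieties*, 2nd ed., Cambridge University Press, 2010.

[Br] Y. Brunebarbe, A strong hyperbolicity property of locally symmetric varieties, *Ann. Sci. Éc. Norm. Supér.* 53 (2020).

[BT] B. Bakker, J. Tsimerman, $p$-torsion monodromy representations of elliptic curves over geometric function fields, *Ann. of Math.* 184 (2016).

[Du] J. Duval, Sur le lemme de Brody, *Invent. Math.* 173 (2008).

[FP] K. Fujiwara, P. Papasoglu, Asymptotic dimension of planes and planar graphs, *Trans. Amer. Math. Soc.* 374 (2021).

[GG] M. Green, P. Griffiths, Two applications of algebraic geometry to entire holomorphic mappings, in *The Chern Symposium 1979*, Springer, 1980.

[GHS1] V. Gritsenko, K. Hulek, G. K. Sankaran, The Kodaira dimension of the moduli of K3 surfaces, *Invent. Math.* 169 (2007).

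[GHS2] V. Gritsenko, K. Hulek, G. K. Sankaran, Abelianisation of orthogonal groups and the fundamental group of modular varieties, *J. Algebra* 322 (2009).

[HT] J.-M. Hwang, W.-K. To, Volumes of complex analytic subvarieties of Hermitian symmetric spaces, *Amer. J. Math.* 124 (2002).

[JL] M. Jørgensen, U. Lang, Geodesic spaces of low Nagata dimension, arXiv:2004.10576.

[Ko] S. Kobayashi, *Hyperbolic complex spaces*, Springer, 1998.

[KPR] P. Klein, S. Plotkin, S. Rao, Excluded minors, network decomposition, and multicommodity flow, *Proc. 25th ACM STOC* (1993).

[La] S. Lang, Hyperbolic and Diophantine analysis, *Bull. Amer. Math. Soc.* 14 (1986).

[Lo] E. Looijenga, Compactifications defined by arrangements II, *Duke Math. J.* 119 (2003).

[LYY] Q. Liu, Y. Yang, Z. You, Brody hyperbolicity and genus-zero isoperimetric inequalities, arXiv:2612.15120.

[MS] D. McDuff, D. Salamon, *$J$-holomorphic curves and symplectic topology*, 2nd ed., Amer. Math. Soc., 2012.

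[Na] A. Nadel, The nonexistence of certain level structures on abelian varieties over complex function fields, *Ann. of Math.* 129 (1989).

[Ni] V. V. Nikulin, Integral symmetric bilinear forms and some of their applications, *Math. USSR Izv.* 14 (1980).

[Pi] R. Pink, *Arithmetical compactification of mixed Shimura varieties*, Bonner Math. Schriften 209, 1990.

[Ro] E. Rousseau, Hyperbolicity, automorphic forms and Siegel modular varieties, *Ann. Sci. Éc. Norm. Supér.* 49 (2016).

[RT] E. Rousseau, F. Touzet, Curves in Hilbert modular varieties, *Asian J. Math.* 22 (2018).

[Sa] B. Saleur, Inégalité d'Ahlfors en dimension supérieure, *Math. Ann.* (arXiv preprint, 2008).

[Tu] W. T. Tutte, Toward a theory of crossing numbers, *J. Combin. Theory* 8 (1970).
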